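\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{Tr}
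\DeclareMathOperator{\n}{N}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Twisted Fermat hypersurfaces]{Twisted Fermat hypersurfaces and Artin's problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A form of degree $k\geq 3$ over a number field $K$, indefinite at the real places, is shown to have a non-singular zero over $K$ whenever it splits over $\overline K$ as a sum of at least $16k^2$ forms in disjoint sets of variables. The result applies to every twist of the Fermat form, and the order of magnitude $k^2$ is best possible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The circle method is exponentially more efficient for diagonal forms than for general ones. The generating function of a diagonal form factorises, and most of the factors can be handled by a mean value estimate. Whether a form is diagonal, however, depends on the ground field. Let $L/K$ be an extension of number fields of degree $n$ and let $\delta\in L^\times$. The trace form
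\begin{equation}\label{eq:Phi}
\Phi(x)=\tr_{L/K}(\delta x^k)
\end{equation}
is a form of degree $k$ in $n$ variables over $K$, which becomes $X_1^k+\cdots+X_n^k$ over $\overline K$. Its generating function is a single exponential sum over the integers of $L$, evaluated at frequencies which come from $K$, and the factorisation is lost.

The purpose of this paper is to show that quadratically many variables nonetheless guarantee a zero. Artin conjectured that a form of degree $k$ in more than $k^2$ variables has a non-trivial zero over any $p$-adic field, and the global version of his problem asks for a zero over $K$ when there is no real obstruction. Davenport and Lewis \cite{DL} settled this for diagonal forms over $\QQ_p$, and over $\QQ$ outside a finite range of degrees. For general forms, Arkhipov and Karatsuba \cite{AK} showed that no bound polynomial in $k$ is possible. We prove that Artin's order of magnitude is correct under a purely geometric hypothesis.

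Given a non-zero form $F$ over $K$, let $s(F)$ be the largest $s$ such that
$$
F=F_1+\cdots+F_s
$$
after an invertible linear change of variables over $\overline K$, where the $F_i$ are non-zero forms in pairwise disjoint sets of variables. The summands may be singular and may involve any number of variables. We call $F$ indefinite if it takes both signs at every real place of $K$.

\begin{theorem}\label{t:main}
Let $K$ be a number field and let $F$ be an indefinite form of degree $k\geq 3$ over $K$. If $s(F)\geq 16k^2$ then $F$ has a non-singular zero over $K$, and the variety of its non-singular zeros satisfies weak approximation.
\end{theorem}

In particular, suppose that $X\subseteq \mathbb{P}_K^{n-1}$ is projectively equivalent over $\overline K$ to the Fermat hypersurface of degree $k$, and that $n\geq 16k^2$. Then $X$ satisfies the Hasse principle and weak approximation, and $X(K)\neq\emptyset$ if $k$ is odd or $K$ is totally imaginary. We do not claim that the constant $16$ is optimal. The order $k^2$ is optimal, since for $k=p-1$ the indefinite form
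$$
\sum_{0\leq i<k}(-p)^i\left(X_{i,1}^k+\cdots+X_{i,k}^k\right)
$$
has $s(F)=k^2$ and no non-trivial zero over $\QQ_p$.

Forms that can be diagonalised over $\CC$ were considered by Birch and Davenport \cite{BD}, who extended Weyl's inequality to them. This leads to a number of variables that is exponential in $k$, as do the results for general non-singular forms. For these the Hasse principle holds when $n>(k-1)2^k$, by work of Birch \cite{birch} over $\QQ$ and Skinner \cite{skinner} over $K$, and Diao and Wurzinger \cite{DW} have recently obtained $n\geq 2^{k+1}-3$ over $\QQ$. For twisted Fermat hypersurfaces Theorem \ref{t:main} improves on the first bound for $k\geq 8$ and on the second for $k\geq 10$. It also dispenses with the hypothesis of $p$-adic solubility, which Wooley's general theorem \cite{wooley-local} supplies when $n>k^{2^k}$. Much more is known for cubic forms \cite{BBGW,BV}. Over $\FF_q(t)$, with $q$ large and characteristic greater than $k$, Hase-Liu \cite{HL} has proved Birch's theorem with quadratically many variables.

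We will deduce Theorem \ref{t:main} from two results about the forms \eqref{eq:Phi}, in which $L$ is now allowed to be an \'etale algebra. The first is local.

\begin{theorem}\label{t:local}
Let $K$ be a finite extension of $\QQ_p$, let $L$ be an \'etale $K$-algebra of degree $n\geq 4k^2$ and let $\delta\in L^\times$. Then $\tr_{L/K}(\delta x^k)=0$ for some non-zero $x\in L$.
\end{theorem}

For diagonal forms, a quadratic bound independent of the field is due to Skinner \cite{skinner-local}. As in that work, our proof regards one equation over $K$ as a system over $\QQ_p$ and uses a Chevalley--Warning argument modulo prime powers, in the manner of Schanuel \cite{schanuel}. The additional point is that the mixed terms of $x^k$ are sufficiently divisible by $p$ to cost nothing.

The second result is our main analytic tool. Let $K$ be a number field of degree $d$, let $L$ be an \'etale $K$-algebra of degree $n$ with maximal order $\cO$, and put $L_\RR=L\otimes_\QQ\RR$. Let $\Phi$ be given by \eqref{eq:Phi}, with $\delta\in\cO\cap L^\times$.

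\begin{theorem}\label{t:count}
Assume that $k\geq 3$ and $n\geq 16k^2$. Let $\mathcal{U}$ be a neighbourhood of a point $\xi\in L_\RR^\times$ with $\Phi(\xi)=0$. Let $x_0\in\cO$ and let $M$ be a positive integer, such that $\Phi$ has a non-trivial zero in $x_0+M\cO_\fp$ for every prime $\fp\mid M$ of $K$. Then there exists $C>0$ such that
$$
\#\{x\in (x_0+M\cO)\cap P\,\mathcal{U}:\ \Phi(x)=0\}\gg P^{(n-k)d}(\log P)^{-C}
$$
for all sufficiently large $P$.
\end{theorem}

Since the generating function need not factorise, the whole saving has to come from a pointwise bound. We attach a height $R$ to each frequency. The frequencies of height at most $R$ have measure about $R^2P^{-kd}$, and we show that the generating function saves $R^{0.13n/k^2}$ once $x$ is required to have many prime factors of a prescribed size.

The mechanism behind this saving is Vinogradov's bilinear method, as developed for smooth Weyl sums over $\QQ$ by Vaughan \cite{vaughan} and Wooley \cite{wooley-large,wooley-smooth}. The absence of a factor $\log k$ on the extreme minor arcs was exploited by Br\"udern and Wooley \cite{BW}. Smooth Weyl sums over number fields have been used in Waring's problem, most recently by Davidson and Wooley \cite{DaW}. Here the degree of $L$ plays the part of the number of variables, and so we must work at every height with no loss in terms of this degree. The estimates that we need are proved in full in \S\ref{s:mean} and \S\ref{s:sums}.

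Implied constants may depend on the fields and the other fixed data, and on $\ve>0$ when it appears. The parameter $P$ is always taken to be sufficiently large.

\section{Technical preliminaries}\label{s:prelim}

Let $E$ be a number field, with ring of integers $\fo_E$ and inverse different $\hat\fo_E$, and put $E_\RR=E\otimes_\QQ\RR$. For $x\in E_\RR$ and an embedding $\sigma:E\to\CC$ we write $x_\sigma$ for the corresponding coordinate, and we set
$$
\langle x\rangle=\max_\sigma|x_\sigma|,\qquad \psi_E(x)=\exp(2\pi i\tr_{E/\QQ}x).
$$
Products over $\sigma$ run over all $[E:\QQ]$ embeddings. The symbol $\n$ denotes the absolute norm of an ideal, or the modulus of the norm of an element. Outside \S\ref{s:local} the ground field $K$ is a number field of degree $d$, and we write $\fo=\fo_K$ and $V=K_\RR$.

\begin{lemma}\label{lem:geom}
Let $\fa$ be a non-zero fractional ideal of $E$ and let $X_\sigma=X_{\overline\sigma}$ be positive real numbers. Then the following hold, with constants depending only on $E$:
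\begin{enumerate}
\item[(i)] there are $O(1+\prod_\sigma X_\sigma/\n\fa)$ elements $x\in\fa$ with $|x_\sigma|\leq X_\sigma$ for all $\sigma$;
\item[(ii)] if $\prod_\sigma X_\sigma=\n\fa$, then some $x\in\fa$ has $|x_\sigma|\asymp X_\sigma$ for all $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every non-zero $x\in\fa$ has $\n x\geq\n\fa$. This proves (i) when $\prod X_\sigma<\n\fa$. Otherwise we cover the region by $O(\prod X_\sigma/\n\fa)$ homothetic copies of itself, each so small that it contains at most one point of $\fa$. In (ii), Minkowski's theorem gives a non-zero $x\in\fa$ with $|x_\sigma|\ll X_\sigma$, and the lower bounds follow from $\n x\geq \n\fa$.
\end{proof}

\subsection{The height of a frequency}

Let $\TT=V/\hat\fo$, with Haar probability measure $\mathrm{d}\alpha$. For $\gamma\in K$ define the denominator
$$
\fq_\gamma=\{q\in\fo:q\gamma\in\hat\fo\}.
$$
At most $\n\fq$ classes $\gamma\in K/\hat\fo$ have $\fq_\gamma=\fq$. Following Browning and Vishe \cite[\S 5]{BV}, we measure the size of $\theta\in V$ by
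$$
\cH(\theta)=\prod_\sigma\max\{1,|\theta_\sigma|\}.
$$
The \emph{height} of a representation
\begin{equation}\label{eq:rep}
\alpha=\gamma+P^{-k}\theta,\qquad \gamma\in K,\quad \theta\in V,
\end{equation}
is defined to be $\n\fq_\gamma\,\cH(\theta)$. Let $\fM(R)\subseteq\TT$ be the set of frequencies that have a representation of height at most $R$.

\begin{lemma}\label{lem:arcs}
For $R\geq 1$ the set $\fM(R)$ has measure $O(R^{2+\ve}P^{-kd})$. Moreover, $\fM(R)=\TT$ for some $R\ll P^{kd/2}$.
\end{lemma}

\begin{proof}
The region $\cH(\theta)\leq T$ has volume $O(T^{1+\ve})$. Hence the measure is
$$
\ll P^{-kd}\sum_{\n\fq\leq R}\n\fq\,(R/\n\fq)^{1+\ve}\ll R^{2+\ve}P^{-kd}.
$$
Given $\alpha\in V$, Minkowski's theorem produces $q\in\fo$ and $a\in\hat\fo$, not both zero, with $\langle q\rangle\ll P^{k/2}$ and $\langle q\alpha-a\rangle\leq P^{-k/2}$. Since $P$ is large we have $q\neq 0$. Taking $\gamma=a/q$ gives $\n\fq_\gamma\leq\n q$, and the height is at most
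$$
\prod_\sigma\max\{|q_\sigma|,\,P^k|(q\alpha-a)_\sigma|\}\ll P^{kd/2}.
$$
This proves the second assertion.
\end{proof}

\subsection{A bilinear inequality}

Let $E/K$ be a finite extension, with relative different $\mathfrak{d}_{E/K}$, and put $m=[E:\QQ]$. For non-zero $\lambda\in\fo_E$ and a non-zero ideal $\fq\subseteq\fo$, we write $(\lambda,\fq)=\lambda\fo_E+\fq\fo_E$. If $\gamma\in K$ and $c\in\fo_E$ satisfy $\gamma\lambda c\in\hat\fo_E$, then $\fq_\gamma\fo_E$ divides $\lambda c\,\mathfrak{d}_{E/K}$. Hence
\begin{equation}\label{eq:denom}
\n\{c\in\fo_E:\gamma\lambda c\in\hat\fo_E\}\gg\frac{(\n\fq_\gamma)^{[E:K]}}{\n(\lambda,\fq_\gamma)}.
\end{equation}
The next result applies however unevenly $\theta$ is distributed among the infinite places.

\begin{lemma}\label{lem:bilinear}
Suppose that \eqref{eq:rep} has height $Z_0^d$ and let $1\leq Z\leq Z_0$. Let $\lambda\in\fo_E$ satisfy $|\lambda_\sigma|\asymp P^k/Z^2$ for all $\sigma$. If $a$ and $a'$ are complex functions supported on elements $b\in\fo_E$ with $\langle b\rangle\ll Z$, then
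$$
\Big|\sum_{b,c}a(b)a'(c)\psi_E(\alpha\lambda bc)\Big|^2\ll Z_0^m\,\n(\lambda,\fq_\gamma)\,\|a\|_2^2\,\|a'\|_2^2.
$$
\end{lemma}

\begin{proof}
We apply Cauchy's inequality in $b$ and majorise the range of $b$ by $\omega(b/Z)$, where $\omega$ is a fixed non-negative Schwartz function whose Fourier transform has compact support. By Poisson summation the left hand side is
$$
\ll Z^m\mathcal{N}\,\|a\|_2^2\,\|a'\|_2^2,
$$
where $\mathcal N$ counts the $c\in\fo_E$ with $\langle c\rangle\ll Z$ for which $\langle\alpha\lambda c-\eta\rangle\ll 1/Z$ for some $\eta\in\hat\fo_E$. For each such $c$ we fix a choice of $\eta$, so that
\begin{equation}\label{eq:near}
\gamma\lambda c-\eta=-P^{-k}\theta\lambda c+O(1/Z).
\end{equation}

By Lemma \ref{lem:geom}(ii) there exists $q\in\fq_\gamma$ with $|q_\sigma|\asymp Z_0/\max\{1,|\theta_\sigma|\}$ for all $\sigma$. Since $q\gamma\in\hat\fo\subseteq\hat\fo_E$, the element $\zeta=q(\gamma\lambda c-\eta)$ lies in $\hat\fo_E$. It follows from \eqref{eq:near} that $\langle\zeta\rangle\ll Z_0/Z$, and so $\zeta$ takes $O((Z_0/Z)^m)$ values.

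Let $c_0$ be the difference of two values of $c$ that give the same $\zeta$. Then $\gamma\lambda c_0\in\hat\fo_E$. Furthermore, \eqref{eq:near} and the bound $\langle c_0\rangle\ll Z$ show that
$$
|c_{0,\sigma}|\ll Z/\max\{1,|\theta_\sigma|\}
$$
for every embedding $\sigma$ of $E$. The product of these bounds is $Z^m\cH(\theta)^{-[E:K]}\leq(\n\fq_\gamma)^{[E:K]}$. By \eqref{eq:denom} and Lemma \ref{lem:geom}(i) there are $O(\n(\lambda,\fq_\gamma))$ choices for $c_0$. Thus $\mathcal N\ll (Z_0/Z)^m\n(\lambda,\fq_\gamma)$, and the lemma follows.
\end{proof}

\subsection{Descent of a splitting}

Let $F$ be a form of degree $k\geq 3$ on a $K$-vector space $\cV$, and let $\Theta$ be the associated symmetric multilinear form. The radical of $F$ consists of the $\x\in\cV$ for which $\Theta(\x,\cdot,\dots,\cdot)=0$, and $F$ is non-degenerate if its radical is zero. The following result rests on Harrison's theory of the centre of a form \cite{harrison}.

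\begin{lemma}\label{lem:descent}
Let $F$ be non-degenerate. Then $\cV$ is a module over an \'etale $K$-algebra $L$ of degree $n\geq s(F)$, and there is a polynomial map $G:\cV\to L$ such that
$$
F(\x)=\tr_{L/K}G(\x),\qquad G(x\,\x)=x^kG(\x)\quad(x\in L).
$$
Over $\overline K$, the $n$ components $G_1,\dots,G_n$ of $G$ are non-zero forms in disjoint sets of variables.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of endomorphisms $T$ of $\cV$ for which $\Theta(T\x,\y,\dots)=\Theta(\x,T\y,\dots)$ identically. Such a $T$ can be moved between any two arguments of $\Theta$. Since $k\geq 3$, any $T,T'\in\mathcal Z$ satisfy
$$
\Theta(TT'\x,\y,\z,\dots)=\Theta(\x,T\y,T'\z,\dots)=\Theta(T'T\x,\y,\z,\dots).
$$
Hence $TT'=T'T$, from which it also follows that $TT'\in\mathcal Z$. Thus $\mathcal Z$ is a finite-dimensional commutative $K$-algebra, and its formation commutes with extension of scalars. The projections onto the blocks of a splitting of $F$ give $s(F)$ non-zero orthogonal idempotents in $\mathcal Z\otimes\overline K$. By Wedderburn's principal theorem $\mathcal Z$ is the direct sum of its nilradical and an \'etale subalgebra $L$. The degree of $L$ is therefore at least $s(F)$.

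Define $\Theta_L:\cV^k\to L$ by requiring that
$$
\tr_{L/K}\left(x\,\Theta_L(\x_1,\dots,\x_k)\right)=\Theta(x\,\x_1,\x_2,\dots,\x_k)
$$
for all $x\in L$. This map is symmetric and $L$-multilinear, and we take $G(\x)=\Theta_L(\x,\dots,\x)$. The primitive idempotents of $L\otimes\overline K$ decompose $\cV\otimes\overline K$ into $n$ non-zero subspaces, and $G_i$ depends only on the $i$th of these. If $G_i$ vanished then that subspace would lie in the radical.
\end{proof}

\section{Trace forms over local fields}\label{s:local}

We now prove Theorem \ref{t:local}. In this section only, $K$ is an extension of $\QQ_p$ of degree $D$ and ramification index $e$, with valuation ring $\fo$ and uniformiser $\varpi$. We write $\ord$ for the valuation on $\overline K$ with $\ord\varpi=1$, and we put $k=p^\tau k_0$ with $p\nmid k_0$.

Let $\cO$ be the maximal order of $L$ and let $\Delta\in\cO$ generate the different of $L/K$. For $y\in L$, let $\ell(y)$ be the minimum of $\ord(\Delta y)$ over the field factors of $L$. The definition of the different gives
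\begin{equation}\label{eq:trace-ideal}
\tr_{L/K}(y\cO)=\varpi^{\lfloor\ell(y)\rfloor}\fo
\end{equation}
for $y\neq 0$. Let $i_0=\lfloor e/(p-1)\rfloor$ and define
$$
(\nu,b)=\begin{cases}(\tau+1,\ e-i_0),&\text{if $p$ is odd,}\\ (\tau+2,\ e),&\text{if $p=2$.}\end{cases}
$$
In both cases we have $b+i_0=e(\nu-\tau)$ and $e/2\leq b\leq e$.

\begin{lemma}\label{lem:lift}
Suppose that $a\in\ZZ$ and $x\in L$ satisfy $a\leq\ell(\delta x^k)<a+b$ and $\Phi(x)\in p^\nu\varpi^a\fo$. Then $\Phi$ has a non-trivial zero.
\end{lemma}

\begin{proof}
Let $\rho=p^\tau\varpi^{i_0+1}$. Since $\ord(\rho/k)>e/(p-1)$, every $u\in 1+\rho\cO$ is the $k$th power of the unit $\exp(k^{-1}\log u)$. Put $y=\delta x^k$. Then \eqref{eq:trace-ideal} gives
$$
\tr_{L/K}(\rho y\cO)\supseteq p^\tau\varpi^{i_0+a+b}\fo=p^\nu\varpi^a\fo.
$$
Hence $\tr_{L/K}(yu)=0$ for some $u\in1+\rho\cO$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
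For $a\in\ZZ$ consider the lattice $\Lambda_a=\{x\in L:\ell(\delta x^k)\geq a\}$. We have $\Lambda_{a+ke}=p\Lambda_a$, so that each $\Lambda_a/\Lambda_{a+b}$ is a vector space over $\FF_p$. As $a$ runs through $0,\dots,ke-1$, the dimensions of these spaces add up to $bnD$. We may therefore fix $a$ for which the dimension $T$ is at least $bnD/(ke)$. Thus $T\geq 2kD$ if $p$ is odd and $T\geq 4kD$ if $p=2$. In either case
\begin{equation}\label{eq:T}
T>D\sum_{0\leq j<\nu}k_0p^j.
\end{equation}

Let $z_1,\dots,z_T\in\Lambda_a$ lift a basis of $\Lambda_a/\Lambda_{a+b}$. For $\mathbf t\in\FF_p^T$ we put
$$
x(\mathbf t)=[t_1]z_1+\cdots+[t_T]z_T,
$$
where $[t]\in\ZZ_p$ is the Teichm\"uller lift of $t$. If $\mathbf t\neq\mathbf 0$ then $x(\mathbf t)\in\Lambda_a\setminus\Lambda_{a+b}$. By Lemma \ref{lem:lift} it suffices to find $\mathbf t\neq\mathbf 0$ such that $\varpi^{-a}\Phi(x(\mathbf t))\in p^\nu\fo$.

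For a multi-index $I=(I_1,\dots,I_T)$ of degree $k$ we have $\ell(\delta\z^I)\geq a$, whence $c_I=\varpi^{-a}\tr_{L/K}(\delta\z^I)$ belongs to $\fo$. In this notation
\begin{equation}\label{eq:expand}
\varpi^{-a}\Phi(x(\mathbf t))=\sum_{|I|=k}\binom{k}{I}c_I\,[\mathbf t^I].
\end{equation}
Let $p^g$ be the largest power of $p$ that divides every entry of $I$, so that $g\leq \tau$. Since $k$ divides $I_l\binom{k}{I}$ for each $l$, the multinomial coefficient is divisible by $p^{\tau-g}$. On the other hand $\mathbf t^I=\mathbf t^{I/p^g}$ on $\FF_p^T$, and the latter monomial has degree $k_0p^{\tau-g}$.

We now take coordinates with respect to a $\ZZ_p$-basis of $\fo$ and expand the coefficients in Teichm\"uller digits. Modulo $p^\nu$, each of the $D$ coordinates of \eqref{eq:expand} becomes a fixed finite sum of terms
$$
p^u[c\,\mathbf t^J],\qquad 0\leq u<\nu,\quad c\in\FF_p,\quad 1\leq|J|\leq k_0p^u.
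$$
Identify $\ZZ_p$ with the ring of Witt vectors of $\FF_p$. Such a term has component $c\,\mathbf t^J$ in position $u$, and its other components are zero. The $j$th Witt addition polynomial is isobaric of weight $p^j$ when components in position $u$ are given weight $p^u$. Hence the $j$th component of the sum is a polynomial in $\mathbf t$, with no constant term and of degree at most $k_0p^j$.

We require the components with $j<\nu$ to vanish in each of the $D$ coordinates. By \eqref{eq:T} and the Chevalley--Warning theorem, this system has a solution $\mathbf t\neq\mathbf 0$.
\end{proof}

\section{Mean values for products of primes}\label{s:mean}

We return to number fields and introduce the parameters
\begin{equation}\label{eq:param}
B=2000k^2,\quad A=5Bd,\quad r=1000A,\quad Y=P^{1/(r+A)},\quad R_0=Y^{Bd}.
\end{equation}
In particular $R_0=P^{1/5005}$ and $Y^A=R_0^5$.

Let $E/K$ be a finite extension and put $m=[E:\QQ]$. By the Chebotarev density theorem, there are $\gg Y^m/\log Y$ rational primes $p\in(Y^m,2Y^m]$ that split completely in the Hilbert class field of $E$. Each of them is the norm of a prime element $\pi\in\fo_E$. After multiplication by a unit we may assume that $|\pi_\sigma|\asymp Y$ for all $\sigma$ (see \cite[Lemma 2.1]{BV}). We fix sets $\cP_1,\dots,\cP_r$ of such elements, each of cardinality
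$$
h=\lfloor Y^m/(\log Y)^2\rfloor,
$$
in such a way that all $rh$ norms are distinct.

For $I\subseteq\{1,\dots,r\}$ let $\cA_I$ be the set of products $\prod_{i\in I}\pi_i$ with $\pi_i\in\cP_i$. Let $J_s(I)$ be the number of solutions of
$$
u_1^k+\cdots+u_s^k=u_{s+1}^k+\cdots+u_{2s}^k
$$
with $u_1,\dots,u_{2s}\in\cA_I$, and put
$$
\rho_s(j)=h^{-2sj}\max_{\#I=j}J_s(I),\qquad \kappa_s=k\left(1-(1-1/k)^s\right).
$$
We note that $\kappa_s\leq\min\{s,k\}$ and $\kappa_{s+1}=1+(1-1/k)\kappa_s$. The proof of the next result adapts the iteration in \cite{vaughan,wooley-large}.

\begin{lemma}\label{lem:mean}
For $s\geq1$ and $0\leq j\leq r$ we have $\rho_s(j)\ll_s h^{sk-j\kappa_s}$.
\end{lemma}

\begin{proof}
We argue by induction on $s$, and for each $s$ by induction on $j$. We have $\rho_1(j)=h^{-j}$ and $\rho_s(0)=1$. It remains to bound $J_{s+1}(I)$ when $s\geq1$ and $\#I=j\geq1$. For any index set $I'$ we write
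$$
f_{I'}(\beta)=\sum_{u\in\cA_{I'}}\psi_E(\beta u^k).
$$
Integrals will be taken over $E_\RR/\hat\fo_E$, with total mass $1$. Fix $I_1\subseteq I$ of cardinality $l=\lceil j/k\rceil$ and put $I_2=I\setminus I_1$. Now $J_{s+1}(I)$ counts the solutions in $\cA_I$ of
$$
u^k-v^k=u_1^k+\cdots+u_s^k-u_{s+1}^k-\cdots-u_{2s}^k.
$$
We call a solution \emph{bad} if, for some $i\in I_1$, an element of $\cP_i$ divides both $uv$ and $u_1\cdots u_{2s}$. Otherwise we call it \emph{good}.

By H\"older's inequality the number of bad solutions is
$$
\ll\sum_{i\in I_1}\sum_{\pi\in\cP_i}\int|f_{I\setminus\{i\}}(\pi^k\beta)|^2|f_I(\beta)|^{2s}\d\beta
\ll h\max_{i\in I_1}J_{s+1}(I\setminus\{i\})^{\frac1{s+1}}J_{s+1}(I)^{\frac{s}{s+1}}.
$$
If at least half of the solutions are bad, then it follows that
$$
h^{-2(s+1)j}J_{s+1}(I)\ll h^{-(s+1)}\rho_{s+1}(j-1).
$$
This is acceptable by the induction hypothesis, since $\kappa_{s+1}\leq s+1$.

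In a good solution we write $u_i=g_iv_i$, with $g_i\in\cA_{I_1}$ and $v_i\in\cA_{I_2}$. Given $\mathbf g=(g_1,\dots,g_{2s})$, let $f^{\mathbf g}(\beta)$ be the part of $f_I(\beta)$ in which $u$ is coprime to $g_1\cdots g_{2s}$. The number of good solutions is at most
$$
\sum_{\mathbf g}\int|f^{\mathbf g}(\beta)|^2\prod_{i=1}^{2s}|f_{I_2}(g_i^k\beta)|\d\beta
\leq h^{2sl}\max_{\mathbf g,\,i}\int|f^{\mathbf g}(\beta)|^2|f_{I_2}(g_i^k\beta)|^{2s}\d\beta.
$$
The last integral counts solutions of
$$
u^k-v^k=g^k\left(v_1^k+\cdots+v_s^k-v_{s+1}^k-\cdots-v_{2s}^k\right),
$$
in which $g=g_i$ is fixed and $u,v\in\cA_I$ are coprime to $g$. Since $g$ is coprime to $k$, each $u$ confines $v$ to at most $k^l$ classes modulo $g^k$. We have $\langle v\rangle\ll Y^j$ and $\n g^k\geq Y^{mj}$, so that Lemma \ref{lem:geom}(i) leaves $O(1)$ choices for $v$. Each pair $u,v$ gives at most $J_s(I_2)$ choices for $v_1,\dots,v_{2s}$. Hence there are $O(h^{2sl+j}J_s(I_2))$ good solutions.

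If at least half of the solutions are good, we deduce that
$$
h^{-2(s+1)j}J_{s+1}(I)\ll h^{-j}\rho_s(j-l)\ll h^{sk+\kappa_s-j\kappa_{s+1}},
$$
on using $j-l\geq j(1-1/k)-1$. Since $\kappa_s\leq k$, this completes the induction.
\end{proof}

\section{Exponential sums of degree $k$}\label{s:sums}

We keep the notation of \S\ref{s:mean} and write $\cA_E=\cA_{\{1,\dots,r\}}$. Fix a smooth function $W$ with compact support in $E_\RR^\times$, a positive integer $M$, and elements $x_0,\delta\in\fo_E$ with $\delta\neq0$. Define
\begin{equation}\label{eq:SE}
S_E(\alpha)=\frac1{\#\cA_E}\sum_{w\in\cA_E}\frac{\n w}{P^m}\sum_{\substack{x\in w\fo_E\\ x\equiv x_0\ (\mathrm{mod}\ M)}}W(x/P)\,\psi_E(\alpha\delta x^k).
\end{equation}
The trivial bound for this sum is $O(1)$.

\begin{lemma}\label{lem:weyl}
Suppose that $\alpha$ has a representation \eqref{eq:rep} of height $R$, with $R_0\leq R\ll P^{kd/2}$. Then
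$$
S_E(\alpha)\ll R^{-0.13[E:K]/k^2}.
$$
\end{lemma}

\begin{proof}
Put $\fq=\fq_\gamma$ and $Z_0=R^{1/d}$, so that $Y^B\leq Z_0\ll P^{k/2}$. Let $j$ be the largest integer with $j\leq r/2$ and $Y^{kj}\leq Z_0$. We set
$$
U=Y^j,\qquad Z=U^k,\qquad X=P/U^2.
$$
If $j<r/2$ then $Z>Z_0/Y^k$, while if $j=r/2$ then $Z=(P^{k/2})^{1000/1001}$. In both cases
\begin{equation}\label{eq:Z}
Z_0^{0.999}\ll Z\leq Z_0.
\end{equation}

In \eqref{eq:SE} we write $w=uvw'$, with
$$
u\in\cA_{\{1,\dots,j\}},\qquad v\in\cA_{\{j+1,\dots,2j\}},\qquad w'\in\cA_{\{2j+1,\dots,r\}},
$$
and then $x=uvz$, with $z\in w'\fo_E$. The support of $W$ forces $|z_\sigma|\asymp X$ for all $\sigma$. Such a $z$ has $O(1)$ prime ideal factors of norm exceeding $Y$, and so it arises from $O(1)$ values of $w'$.

For fixed $z$ we separate $u$ from $v$ as follows. The congruence is removed by splitting $u$ and $v$ into classes modulo $M$, and the weight $\n w$ is multiplicative. The points $u/U$, $v/U$ and $z/X$ lie in a fixed compact set. Thus $W(uvz/P)$, viewed as a function of $(u/U,v/U)$ and multiplied by a fixed smooth cut-off, has a Fourier transform with $L^1$-norm $O(1)$. Since $\n w/\#\cA_E\ll Y^\ve$, Fourier inversion gives
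\begin{equation}\label{eq:separate}
S_E(\alpha)\ll Y^\ve X^{-m}\sum_{\substack{z\in\fo_E\\ |z_\sigma|\asymp X}}\sup|\Sigma_z|,
\end{equation}
where
$$
\Sigma_z=h^{-2j}\sum_{u,v}\chi(u)\chi'(v)\psi_E(\alpha\lambda u^kv^k),\qquad\lambda=\delta z^k,
$$
and the supremum is over coefficients $\chi,\chi'$ of modulus at most $1$. Observe that $|\lambda_\sigma|\asymp P^k/Z^2$.

Let $\mu$ be the probability distribution of $u_1^k+\cdots+u_k^k$, where the $u_i$ are independent and uniform in the range of $u$. Define $\mu'$ in the same way for $v$. These distributions are supported on elements $b$ with $\langle b\rangle\ll Z$, and
$$
\|\mu\|_2^2\leq\rho_k(j),\qquad \|\mu'\|_2^2\leq\rho_k(j).
$$
H\"older's inequality in $u$ gives
$$
|\Sigma_z|^k\leq h^{-j}\sum_u\Big|h^{-j}\sum_v\chi'(v)\psi_E(\alpha\lambda u^kv^k)\Big|^k
\leq\sum_c\mu'(c)\Big|h^{-j}\sum_u\chi''(u)\psi_E(\alpha\lambda u^kc)\Big|,
$$
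for suitable $\chi''(u)$ of modulus $1$. A second application, now in $c$, gives
$$
|\Sigma_z|^{k^2}\leq\Big|\sum_{b,c}a(b)a'(c)\psi_E(\alpha\lambda bc)\Big|,
$$
with $|a|\leq\mu$ and $|a'|\leq\mu'$. Lemmas \ref{lem:bilinear} and \ref{lem:mean} therefore yield
$$
|\Sigma_z|^{2k^2}\ll Z_0^m\,\n(\lambda,\fq)\,h^{2k^2-2j\kappa_k}.
$$
Here $\n(\lambda,\fq)\ll\n(z,\fq)^k$, and $\kappa_k>0.632k$ since $(1-1/k)^k<0.368$. On recalling \eqref{eq:Z}, we find that
$$
\Sigma_z\ll Y^{m+\ve}\left(Z_0Z^{-1.264}\right)^{m/(2k^2)}\n(z,\fq)\ll Y^{m+\ve}Z_0^{-0.131m/k^2}\n(z,\fq).
$$

An integral ideal $\fa$ contains $O(X^m/\n\fa)$ non-zero elements $z$ with $\langle z\rangle\ll X$. Indeed, there are none unless $\n\fa\ll X^m$, and in that case Lemma \ref{lem:geom}(i) applies. Summing over the $O(Y^\ve)$ divisors $\fa$ of $\fq\fo_E$, we obtain $\sum_z\n(z,\fq)\ll X^mY^\ve$. It now follows from \eqref{eq:separate} that
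$$
S_E(\alpha)\ll Y^{2m}Z_0^{-0.131m/k^2}\leq Z_0^{-0.13m/k^2},
$$
since $Z_0\geq Y^{2000k^2}$. This is the required bound, because $Z_0^m=R^{[E:K]}$.
\end{proof}

\section{Application to trace forms}\label{s:circle}

We are now ready to prove Theorem \ref{t:count}. Write $L=E_1\times\cdots\times E_t$ as a product of fields. Choose smooth functions $W_i\geq0$, compactly supported in $(E_i)_\RR^\times$, such that $W(x)=\prod_iW_i(x_i)$ is supported in $\mathcal U$ and $W(\xi)>0$. We carry out the construction of \S\ref{s:mean} in each $E_i$, using no rational prime more than once in total, and we put $\cA=\cA_{E_1}\times\cdots\times\cA_{E_t}\subseteq\cO$. For $w\in\cA$ let
$$
S_w(\alpha)=\frac{\n w}{P^{nd}}\sum_{x\in w\cO\cap(x_0+M\cO)}W(x/P)\,\psi_K(\alpha\Phi(x)).
$$
The average of $S_w(\alpha)$ over $w\in\cA$ is $S(\alpha)=\prod_iS_{E_i}(\alpha)$. Each $x$ that occurs here is divisible by $O(1)$ elements of $\cA$, and $\n w/\#\cA\ll(\log P)^{2rt}$. By orthogonality it is therefore enough to show that
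\begin{equation}\label{eq:goal}
\int_\TT S(\alpha)\d\alpha\gg P^{-kd}.
\end{equation}

\subsection{Treatment of the minor arcs}

Let $R_0\leq R\ll P^{kd/2}$. Any $\alpha\in\fM(2R)\setminus\fM(R)$ has a representation whose height lies in $(R,2R]$. Hence Lemma \ref{lem:weyl} gives
$$
S(\alpha)\ll R^{-0.13n/k^2}\leq R^{-2.08},
$$
since $n\geq16k^2$. Applying Lemma \ref{lem:arcs} and summing over dyadic values of $R$, we conclude that
\begin{equation}\label{eq:minor}
\int_{\TT\setminus\fM(R_0)}|S(\alpha)|\d\alpha\ll R_0^{-0.07}P^{-kd}.
\end{equation}

\subsection{Treatment of the major arcs}

Each $\alpha\in\fM(R_0)$ has just one representation of height at most $R_0$, if $\gamma$ is taken modulo $\hat\fo$. Indeed, two such representations with $\gamma\neq\gamma'$ would give
$$
R_0^{-2}\ll\n(\gamma-\gamma')=P^{-kd}\n(\theta-\theta')\ll R_0^2P^{-kd},
$$
contrary to \eqref{eq:param}.

Let $\alpha=\gamma+P^{-k}\theta$ be this representation and put $Q=\n\fq_\gamma$. Since $w$ is coprime to $M$, the variable $x$ in $S_w(\alpha)$ runs over a coset of $Mw\cO$. The function $\psi_K(\gamma\Phi(x))$ is periodic modulo $QMw\cO$, and we let $C_w(\gamma)$ denote its mean value on this coset. The lattice $QMw\cO$ has a fundamental cell of diameter $O(R_0Y^r)$, and the function $W(x/P)\psi_K(\theta\Phi(x/P))$ has gradient $O(R_0/P)$. Comparing sums with integrals, and noting that $R_0^2Y^r/P=R_0^{-3}$, we obtain
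\begin{equation}\label{eq:approx}
S_w(\alpha)=c_1C_w(\gamma)I(\theta)+O(R_0^{-3}),\qquad I(\theta)=\int_{L_\RR}W(x)\psi_K(\theta\Phi(x))\d x.
\end{equation}
Here $c_1>0$ depends only on $L$ and $M$.

\begin{lemma}\label{lem:integral}
The integral $\mathfrak I=\int_VI(\theta)\d\theta$ is absolutely convergent and positive.
\end{lemma}

\begin{proof}
The map $\Phi:L_\RR\to V$ has differential $y\mapsto k\tr_{L/K}(\delta x^{k-1}y)$ at $x$, which is surjective when $x\in L_\RR^\times$. The push-forward of $W(x)\d x$ therefore has a smooth and compactly supported density. This density is positive at $0$, since $W\geq 0$, $W(\xi)>0$ and $\Phi(\xi)=0$. Its Fourier transform is $I(\theta)$, and the lemma follows by Fourier inversion.
\end{proof}

We define $C_1(\gamma)$ in the same way as $C_w(\gamma)$, but with $w=1$.

\begin{lemma}\label{lem:series}
We have $C_w(\gamma)\ll(\n\fq_\gamma)^{-3}$, uniformly for $w\in\cA\cup\{1\}$, and $C_w(\gamma)=C_1(\gamma)$ if $\n\fq_\gamma\leq Y$. The series
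$$
\mathfrak S=\sum_{\gamma\in K/\hat\fo}C_1(\gamma)
$$
is absolutely convergent and positive.
\end{lemma}

\begin{proof}
We use the following theorem of Hua \cite{hua}. Let $f\in E[y]$ have degree $k$, and let $\mathfrak f$ be the ideal of those $c\in\fo_E$ which multiply every non-constant coefficient of $f$ into $\hat\fo_E$. Then the mean value of $\psi_E(f(y))$ over $y\in\fo_E$ is $O_{E,k,\ve}((\n\mathfrak f)^{-1/k+\ve})$.

Now $C_w(\gamma)$ is a product of $t$ such mean values, and the $i$th polynomial has leading coefficient $\gamma\delta_iM^kw_i^k$. The prime factors of $w$ are unramified, have degree one and lie over distinct rational primes. Hence $\prod_i\n(w_i^k,\fq_\gamma)\leq\n\fq_\gamma$, and \eqref{eq:denom} gives
$$
C_w(\gamma)\ll(\n\fq_\gamma)^{-(n-1)/k+\ve}\ll(\n\fq_\gamma)^{-3}.
$$
If $\n\fq_\gamma\leq Y$ then $w$ is coprime to $M\n\fq_\gamma$, and $C_w(\gamma)=C_1(\gamma)$ by the Chinese remainder theorem.

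The first bound shows that $\mathfrak S$ converges absolutely. By the Chinese remainder theorem and orthogonality, it is the absolutely convergent product of the factors
$$
\lim_{l\to\infty}(\n\fp)^l\,\mu_\fp\{x\in x_0+M\cO_\fp:\Phi(x)\equiv0\ (\mathrm{mod}\ \fp^l)\},
$$
where $\mu_\fp$ is the uniform probability measure on $x_0+M\cO_\fp$. This coset contains a non-trivial zero of $\Phi$, by hypothesis if $\fp\mid M$ and by Theorem \ref{t:local} otherwise. Every non-trivial zero of $\Phi$ is non-singular, and so Hensel's lemma shows that each factor is positive.
\end{proof}

We now integrate \eqref{eq:approx} over $\fM(R_0)$. By Lemma \ref{lem:arcs} there is a constant $c_2>0$ such that
$$
P^{kd}\int_{\fM(R_0)}S_w(\alpha)\d\alpha=c_2\sum_{\substack{\gamma\in K/\hat\fo\\ \n\fq_\gamma\leq R_0}}C_w(\gamma)\int_{\cH(\theta)\leq R_0/\n\fq_\gamma}I(\theta)\d\theta+O(R_0^{-1+\ve}).
$$
The terms with $\n\fq_\gamma>Y$ contribute $O(1/Y)$. In the remaining terms we have $C_w(\gamma)=C_1(\gamma)$, and the inner integral is $\mathfrak I+o(1)$ because $R_0/Y\to\infty$. Thus the right hand side is $c_2\mathfrak S\mathfrak I+o(1)$, uniformly in $w$. On averaging over $w$ and recalling \eqref{eq:minor}, we obtain \eqref{eq:goal}. This completes the proof of Theorem \ref{t:count}.

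\section{Final deduction of Theorem \ref{t:main}}

Let $F$ be a form on $\cV$ as in Theorem \ref{t:main}, and let $X^\circ$ be the variety of its non-singular zeros in affine space. The radical of a sum of forms in disjoint variables is the sum of their radicals. Hence passing to the quotient by the radical does not decrease $s(F)$, and it changes $X^\circ$ only by removing a factor which is an affine space. We may therefore assume that $F$ is non-degenerate.

Let $L$ and $G$ be as in Lemma \ref{lem:descent}, so that $n=[L:K]\geq16k^2$. If $\z\in\cV$ and $\delta=G(\z)\in L^\times$, then
\begin{equation}\label{eq:restrict}
F(x\,\z)=\tr_{L/K}(\delta x^k)=\Phi(x)
\end{equation}
for $x\in L$. Such vectors $\z$ exist, since $G_1\cdots G_n$ is a non-zero polynomial. Over any extension of $K$, a non-trivial zero $x$ of $\Phi$ is non-singular, and so it gives a point $x\,\z$ of $X^\circ$.

\subsection{Local points}

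We claim that $X^\circ(K_v)\neq\emptyset$ for every place $v$. For finite $v$ this follows from \eqref{eq:restrict} and Theorem \ref{t:local}, and for complex $v$ it is clear. Let $v$ be real. If $\nabla F$ vanishes at a point then so does each $\nabla G_i$, and hence each $G_i$. The critical locus of $F$ therefore has codimension at least $n\geq2$, and its complement in $\cV\otimes K_v$ is dense and connected. Since $F$ takes both signs, it has a zero in this complement.

\subsection{Conclusion}

Let $\mathcal S$ be a finite set of places and let $\x_v\in X^\circ(K_v)$ for $v\in\mathcal S$. We must find a zero of $F$ in $\cV$ which is arbitrarily close to each $\x_v$. Since local points exist everywhere, we may enlarge $\mathcal S$ so that it consists of the infinite places and all the places above a finite set of rational primes.

An irreducible factor of $G_i$ cannot divide $F$, because it would then divide the non-zero form $F-G_i$, which involves only the other variables. Thus $G_1\cdots G_n$ does not vanish identically on any component of $X^\circ$. By the implicit function theorem we may move each $\x_v$ slightly within $X^\circ(K_v)$, so as to ensure that $G(\x_v)\in(L\otimes K_v)^\times$.

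Choose $\z\in\cV$ very close to $\x_v$ for each $v\in\mathcal S$, and let $\delta=G(\z)$. Then $\delta\in L^\times$ and $G(\x_v)/\delta$ is close to $1$. It follows that $G(\x_v)=\delta y_v^k$ for some $y_v\in L\otimes K_v$ close to $1$. In the notation of \eqref{eq:restrict} we have
$$
\Phi(y_v)=F(\x_v)=0.
$$
Multiplying $\Phi$ by a positive integer does not affect its zeros, and so we may apply Theorem \ref{t:count} to it. We take $\xi=(y_v)_{v\mid\infty}$ and let $\mathcal U$ be a small neighbourhood of $\xi$. We let $M$ be a high power of the product of the rational primes below $\mathcal S$, and we choose $x_0\in\cO$ congruent to $y_v$ modulo $M$ for each finite $v\in\mathcal S$.

For large $P$ we obtain $x\in L$ with $\Phi(x)=0$, such that $x/P$ is close to $y_v$ at the infinite places and $x$ is close to $y_v$ at the finite places of $\mathcal S$. By weak approximation in $K$, there exists $c\in K$ such that $cP$ is close to $1$ at the infinite places and $c$ is close to $1$ at the finite places of $\mathcal S$. Then $cx\,\z\in\cV$ is a zero of $F$ which is close to $\x_v$ for every $v\in\mathcal S$. It is non-singular once the approximation is good enough, and this completes the proof of Theorem \ref{t:main}.

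\end{document}
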